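\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
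\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Span}{Span}

\title{Exact controllability of the bilinear 1D Schr\"odinger equation with two-valued controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantum particle in a one-dimensional box is driven by a field that may take only two values. We prove that switching between these values steers exactly, in finite time, any normalized state of $H^s_{(0)}$, $s>3$, to any other one. The switching times accumulate at finitely many instants. The background potential and the two values are arbitrary. We only assume that the dipolar moment has a nonzero slope at one of the walls and that the system has no reflection symmetry, and both conditions are necessary. We also determine the reachable set for bounded controls. It is the same as for two-valued controls, and it is described by the Fourier coefficients of bounded functions along the perfect squares. It follows that exact controllability in $H^3_{(0)}$, the natural space for $L^2$ controls, holds with bounded controls if and only if the squares form a $\Lambda(2)$ set. This is an open case of a problem of Rudin.
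\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Description of the controlled system}
This article is devoted to the system
\begin{equation}\label{eq:S}
\left\{
\begin{array}{ll}
i\partial_t\psi=-\partial_x^2\psi+V(x)\psi-u(t)\mu(x)\psi, & (t,x)\in(0,T)\times(0,\pi),\\
\psi(t,0)=\psi(t,\pi)=0, & t\in(0,T).
\end{array}
\right.
\end{equation}
The potential $V$ and the dipolar moment $\mu$ are fixed in $H^4((0,\pi),\R)$, and the real function $u$ is the control. The length $\pi$ is a normalization, which makes the free eigenvalues perfect squares. Two real numbers $u_-<u_+$ are fixed throughout. We are interested in controls with values in $\{u_-,u_+\}$, so that the only available action is to choose when to pass from one Hamiltonian to the other. The basic example is $V=0$, $\mu(x)=x$, $u_-=0$: a uniform electric field is turned on and off.

\subsection{Functional settings}
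The scalar product of $L^2((0,\pi),\C)$ is linear in its first argument, and $\Sph$ is the unit sphere. We put $\kappa:=\sqrt{2/\pi}$ and $e_j:=\kappa\sin(j\,\cdot)$ for $j\geq1$. For $s\geq0$, the spaces $H^s_{(0)}$ and $E^s$ are defined by the norms
\[
\|\psi\|_{H^s_{(0)}}^2:=\sum_{j\geq 1}j^{2s}|\la\psi,e_j\ra|^2,\qquad \|\psi\|_{E^s}:=\sum_{j\geq1}j^s|\la\psi,e_j\ra|.
\]
For a control $u$ on $[0,T]$, we write $U_u(t)$ for the propagator of \eqref{eq:S}, and we set $\|u\|_*:=\sup_t|\int_0^tu|$. A function is \emph{regulated} if it is a uniform limit of step functions. For a sequence $z$, we let $z^{>N}:=(z_j\one_{j>N})_j$.

For a compactly supported $g\in L^2(\R)$, define
\[
\F g:=\Big(\int g(t)e^{ij^2t}\,dt\Big)_{j\geq1}.
\]
If $g=(g^+,g^-)$ is a pair of functions, $(\F g)_j$ is computed with $g^+$ for even $j$ and with $g^-$ for odd $j$. Likewise, a sign $\pm$ next to an index $j$ always means the sign of $(-1)^j$.

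Let $Y:=\F(L^\infty((0,2\pi),\C))$. A function $g\in L^\infty(0,2\pi)$ such that $\F g=z$ is called a \emph{lift} of $z$, and $\|z\|_Y$ is the least $L^\infty$ norm of a lift. Let $Y_0$ be the closure in $Y$ of the finitely supported sequences. Our state spaces are
\[
X:=\big\{\psi;\ (j^3\la\psi,e_j\ra)_j\in Y\big\},\qquad X_0:=\big\{\psi;\ (j^3\la\psi,e_j\ra)_j\in Y_0\big\},
\]
with the norm inherited from $Y$. We use the following elementary facts.
\begin{itemize}
\item[(P1)] $\ell^1\subset Y_0\subset Y\subset\ell^2$ continuously. Hence $E^3\subset X_0\subset X\subset H^3_{(0)}$, and multiplication by an $\ell^2$ sequence maps $Y$ into $\ell^1$.
\item[(P2)] Complex conjugation and multiplication by $(e^{ij^2s})_j$, $s\in\R$, are isometries of $Y$ and $Y_0$. Taking $s=\pi$, the projections on even and on odd indices have norm one.
\item[(P3)] If $g$ is supported in an interval of length $2\pi n$, $n\geq 1$ an integer, then $\|\F g\|_Y\leq n\|g\|_\infty$, by periodization. If moreover $g$ is regulated, then $\F g\in Y_0$, because step functions are mapped into $\ell^1$. Conversely, de la Vall\'ee Poussin means show that every $z\in Y_0$ has a continuous periodic lift of norm at most $4\|z\|_Y$.
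\item[(P4)] By the Hahn--Banach theorem, $\|z\|_Y$ is the supremum of $|\sum p_jz_j|$ over the finitely supported $p$ such that $\|\sum p_je^{ij^2t}\|_{L^1(0,2\pi)}\leq1$. A sequence belongs to $Y$ if and only if this supremum is finite.
\end{itemize}

\subsection{Main results}
\begin{defi}
A control is \emph{two-valued} if it is measurable with values in $\{u_-,u_+\}$. It is a \emph{switching control} if, in addition, its discontinuities have finitely many accumulation points. The system \eqref{eq:S} is \emph{exactly controllable} in a space $Z$ with a given class of controls if, for all $\psi_0,\psi_f\in\Sph\cap Z$, there are $T>0$ and a control $u$ in this class such that $U_u(T)\psi_0=\psi_f$.
\end{defi}

Take $V=0$ and assume that the coefficients $|\la\mu e_1,e_j\ra|$ are bounded below by a positive multiple of $j^{-3}$. Then the system is locally exactly controllable around the ground state in $H^3_{(0)}$ with $L^2$ controls, and in $H^{2m+3}_{(0)}$ with $H^m_0$ controls \cite{BL10}. A single control map can serve several values of $m$ \cite{Bou}. In these results a bound on the amplitude comes only from the Sobolev embedding, at the price of smoother data, and the control takes a continuum of values. We address two questions:
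\begin{itemize}
\item which states can be reached with a field of bounded amplitude?
\item does exact controllability survive when only two values of the field are available?
\end{itemize}
The relevant assumptions are
\begin{gather}
(\mu'(0),\mu'(\pi))\neq(0,0),\tag{H1}\label{H1}\\
\text{$V$ and $\mu$ are not both invariant under $x\mapsto\pi-x$.}\tag{H2}\label{H2}
\end{gather}

\begin{thm}\label{thm:main}
Let $V,\mu\in H^4((0,\pi),\R)$ and $u_-<u_+$. Assume \eqref{H1} and \eqref{H2}.
\begin{enumerate}
\item[(i)] The system \eqref{eq:S} is exactly controllable with switching controls in $X_0$. This space contains $H^s_{(0)}$ for every $s>3$.
\item[(ii)] For every $\psi_0\in\Sph\cap X$,
\[
\big\{U_u(T)\psi_0;\ T>0,\ u\text{ two-valued}\big\}=\big\{U_u(T)\psi_0;\ T>0,\ u\in L^\infty((0,T),\R)\big\}=\Sph\cap X.
\]
\end{enumerate}
Conversely, if \eqref{H1} or \eqref{H2} fails, then \eqref{eq:S} is not exactly controllable with bounded controls in any space containing $H^{7/2}_{(0)}$.
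\end{thm}

The endpoint $s=3$ turns out to be a question of arithmetic. The squares are said to form a \emph{$\Lambda(2)$ set} if there is $C>0$ such that
\begin{equation}\label{eq:Lambda2}
\Big(\sum_j|p_j|^2\Big)^{1/2}\leq C\int_0^{2\pi}\Big|\sum_jp_je^{ij^2t}\Big|\,dt\quad\text{for every finitely supported }p.
\end{equation}

\begin{thm}\label{thm:rudin}
Under \eqref{H1} and \eqref{H2}, the following statements are equivalent.
\begin{enumerate}
\item[(a)] The system \eqref{eq:S} is exactly controllable in $H^3_{(0)}$ with bounded controls.
\item[(b)] The system \eqref{eq:S} is exactly controllable in $H^3_{(0)}$ with switching controls.
\item[(c)] The squares form a $\Lambda(2)$ set.
\end{enumerate}
\end{thm}

\begin{rem}
Theorem \ref{thm:main} is unconditional. It applies to the uniform field $\mu(x)=x$ for every $V$, however close $u_-$ and $u_+$ may be. No assumption is made on resonances or on the vanishing of coupling coefficients. Finitely many switchings would not suffice, since they preserve $E^3$ (Lemma \ref{lem:weights}), which does not contain $H^{7/2}_{(0)}$. On the other hand, we give no estimate of the control time, and we do not decide whether (c) holds.
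\end{rem}

The two statements of Theorem \ref{thm:main} are proved together. To this end, $(\cU,\cY,\cX)$ denotes either of the triples
\[
(\text{real bounded functions},\,Y,\,X)\qquad\text{and}\qquad(\text{real regulated functions},\,Y_0,\,X_0).
\]
The space $\cU$ carries the sup norm. In the second case, a two-valued element of $\cU$ is a step function. The argument has four parts.
\begin{itemize}
\item In Section \ref{sec:wp}, we show that the effect of a bounded control on the weighted Fourier coefficients of the state is an explicit boundary term, up to a remainder in $\ell^1$.
\item In Section \ref{sec:moment}, we solve moment problems along the squares with bounded, and then two-valued, functions. The sparsity of the squares modulo suitable integers replaces Ingham's inequality.
\item In Section \ref{sec:approx}, we derive from \eqref{H1} and \eqref{H2} the approximate controllability in $E^s$, and the controllability of a linearized system up to finitely many modes.
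\item In Section \ref{sec:nonlinear}, we build the controls by alternating exact corrections and two-valued approximations on shrinking time windows.
\end{itemize}
Section \ref{sec:rudin} compares $X$ with Sobolev spaces and proves Theorem \ref{thm:rudin}.

\subsection{Bibliography}

\paragraph{Exact controllability results.}
The obstruction of Ball, Marsden and Slemrod \cite{BMS82} excludes exact controllability in $L^2$. In smoother spaces, Beauchard \cite{B05} obtained the first local result. Beauchard and Laurent \cite{BL10} then identified $H^3_{(0)}$ as the natural space for $L^2$ controls, through a smoothing effect which Section \ref{sec:wp} refines. Bournissou \cite{Bou} treated weaker coupling assumptions, with estimates in several norms at once. Global results in large time, for regular states and under generic assumptions, are due to Nersesyan \cite{N10} and to Morancey and Nersesyan \cite{MN15}. From these works we borrow the scheme that combines approximate control, local exact control and time reversal, as well as the idea of shifting the control by a constant. Small-time global exact controllability was recently proved for other models, with several unconstrained controls \cite{N26,BDR26}. To our knowledge, exact controllability of the whole wave function by two-valued controls was not known for any pair $(V,\mu)$.

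\paragraph{Piecewise constant and two-valued controls.}
The geometric method of Chambrion, Mason, Sigalotti and Boscain \cite{CMSB09}, developed in \cite{BCCS12,BCS14}, gives approximate controllability with bounded piecewise constant controls. The closest result to ours is due to Boussa\"id, Caponigro and Chambrion \cite{BCC24}, who control exactly finite-dimensional projections of the state with values in $\{0,1\}$. Section \ref{sec:approx} uses ideas from this line of work: Lie algebras generated by resonant transitions \cite{BCS14}, periodic excitations \cite{C12}, and bounds in terms of the total variation of the control \cite{BCC20}.

\paragraph{About the bang-bang principle.}
Lyapunov's convexity theorem fails in general for infinitely many constraints. Kingman and Robertson \cite{KR68} characterized the families for which it survives. We check their condition for the squares and use the extreme point argument of Lindenstrauss \cite{L66}.

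\paragraph{About the squares.}
Rudin \cite{R60} asked in 1960 whether the squares form a $\Lambda(p)$ set for all $p<4$. To our knowledge, even \eqref{eq:Lambda2} is open. By \cite{FP83}, it would bound the dimension of Hilbert cubes in the squares, another open problem \cite{BEU26}. The growth of the $\Lambda(4)$ constant of the first $N$ squares was studied by Bourgain \cite{B89} and Lewko \cite{Lew26}, and determined by Demeter \cite{D26}. Lewko also exploits linear relations between rational translates, as we do in Section \ref{sec:moment}. For $L^1$ observability inequalities for the Schr\"odinger equation, see \cite{JKSW24}.

\section{Well-posedness with bounded controls}\label{sec:wp}

Let $c\in\R$, $Q:=V-c\mu$ and $v:=u-c$. In this section, constants depend only on $V,\mu,c,T$ and on an upper bound for $\|u\|_\infty$.

By \cite[Lemma 1]{BL10} (see also \cite[Proposition 2.3]{Bou}), the Duhamel operator of the free equation is bounded from $L^2((0,T),H^3\cap H^1_0)$ to $C^0([0,T],H^3_{(0)})$. The fixed point argument of \cite[Proposition 2]{BL10} therefore applies to the potential $V-u\mu$, even for complex $u$. For $\psi_0\in H^3_{(0)}$, it yields a unique solution $\psi$, bounded in $C^0([0,T],H^3_{(0)})$ by $C\|\psi_0\|_{H^3_{(0)}}$. This solution is a holomorphic function of $u\in L^2(0,T)$, Lipschitz on bounded sets.

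Define
\[
\widehat f(p):=\frac1\pi\int_0^\pi f(x)\cos(px)\,dx,\qquad \gamma_f^\pm(\psi):=-2i\kappa\big(f'(0)\psi'(0)\mp f'(\pi)\psi'(\pi)\big).
\]
To a solution we attach a phase, a profile and a pair of traces:
\[
\theta(t):=\int_0^t\big(\widehat V(0)-u(s)\widehat\mu(0)\big)ds,\quad b_j(t):=j^3e^{ij^2t+i\theta(t)}\la\psi(t),e_j\ra,\quad w^\pm(t):=e^{i\theta(t)}\gamma^\pm_\mu(\psi(t)).
\]
The functions $w^\pm$ are continuous. We also need a notion of convergence for oscillating controls.

\begin{defi}
For real controls on $[0,T]$, we write $u^n\leadsto u$ if $(u^n)$ is bounded in $L^\infty$ and, for every $f\in C^0([0,T])$,
\[
\int_0^T(u^n-u)f\to0\qquad\text{and}\qquad\|\F((u^n-u)f)\|_Y\to0.
\]
The first condition implies that $\|u^n-u\|_*\to0$.
\end{defi}

\begin{thm}\label{thm:wp}
Let $T>0$ and $u\in L^\infty((0,T),\C)$.
\begin{enumerate}
\item[(i)] For every $\psi_0\in H^3_{(0)}$ and $t\in[0,T]$,
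\begin{equation}\label{eq:decomp}
b(t)=b(0)+\F(\one_{[0,t]}vw)+\rho(t),\qquad\|\rho(t)\|_{\ell^1}\leq C\|\psi_0\|_{H^3_{(0)}}.
\end{equation}
\item[(ii)] If $u\in\cU$, then $U_u(T)$ and its inverse are bounded on $\cX$, with norm at most $C$. For $\psi_0\in\cX$, the map $u\in\cU\mapsto U_u(T)\psi_0\in\cX$ is $C^1$. Its differential is Lipschitz on bounded sets and is given by
\begin{equation}\label{eq:diff}
h\mapsto iU_u(T)\int_0^Th(t)\,U_u(t)^{-1}\mu\, U_u(t)\psi_0\,dt.
\end{equation}
\item[(iii)] If $u^n\leadsto u$ and $\psi_0\in X$, then $U_{u^n}(T)\psi_0\to U_u(T)\psi_0$ in $X$.
\end{enumerate}
\end{thm}

\subsection{Smoothing effect in \texorpdfstring{$\ell^1$}{l1}}
We define $\rho$ by the equality in \eqref{eq:decomp}. The next proposition contains Theorem \ref{thm:wp}(i), which is the case $N=0$.

\begin{prop}\label{prop:tails}
Let $\|\psi_0\|_{H^3_{(0)}}\leq1$. Then $\|b\|_{C^{3/4}([0,T],\ell^2)}\leq C$. Moreover, there is a sequence $\eps_N\to0$, with the same dependence as the constants, such that for all $N\geq0$ and $t\in[0,T]$,
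\begin{align}
\|\rho(t)^{>N}\|_{\ell^1}&\leq C\|b^{>N/2}\|_{C^{2/3}([0,T],\ell^2)}+\eps_N,\label{eq:tail1}\\
\|\rho(t)^{>N}\|_{\ell^2}&\leq C\int_0^t\|b(s)^{>N/2}\|_{\ell^2}\,ds+\eps_N.\label{eq:tail2}
\end{align}
\end{prop}

\begin{proof}
\step{Step 1: Equation for the profile.}
Let $W:=Q-v\mu$ and $\tilde e_j:=\kappa\cos(j\,\cdot)$. For $f\in H^3\cap H^1_0$, three integrations by parts give
\[
j^3\la f,e_j\ra=-\kappa\big(f''(0)-(-1)^jf''(\pi)\big)-\la f''',\tilde e_j\ra.
\]
Take $f=W\psi$. At the endpoints, $f''=2W'\psi'$. Besides, $f'''=W\psi'''+r$, where $r:=3W'\psi''+3W''\psi'+W'''\psi$ is bounded in $H^1$. Finally,
\[
\psi'''=-\sum_ll^3\la\psi,e_l\ra\tilde e_l,\qquad\la W\tilde e_l,\tilde e_j\ra=\widehat W(j-l)+\widehat W(j+l).
\]
We insert these identities in $i\frac{d}{dt}\la\psi,e_j\ra=j^2\la\psi,e_j\ra+\la W\psi,e_j\ra$. The term $\widehat W(0)$ is absorbed by $\theta$, and we obtain
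\begin{equation}\label{eq:ode}
b_j'=e^{ij^2t}vw^\pm+\sigma^1_j+\sigma^2_j+\sigma^3_j,
\end{equation}
where, with the convention $b_l=0$ for $l\leq0$,
\begin{gather*}
\sigma_j^1:=-e^{ij^2t+i\theta}\gamma_Q^\pm(\psi),\qquad\sigma_j^2:=-i\sum_{p\in\Z\setminus\{0\}}\widehat W(t,p)e^{i(2jp-p^2)t}b_{j-p},\\
\sigma_j^3:=-i\sum_{l\geq1}\widehat W(t,j+l)e^{i(j^2-l^2)t}b_l+ie^{ij^2t+i\theta}\la r,\tilde e_j\ra.
\end{gather*}
Thus $\rho=\rho^1+\rho^2+\rho^3$ with $\rho^m(t):=\int_0^t\sigma^m$. Since $|\widehat W(t,p)|\leq Cp^{-2}$, the sequences $\sigma^2(t)$ and $\sigma^3(t)$ are bounded in $\ell^2$, and $|b_j'|\leq C$ uniformly in $j$.

\step{Step 2: H\"older continuity.}
Let $J$ be an interval of length $\delta\leq1$. Majorize $\one_J$ by a nonnegative function of integral $C\delta$ whose Fourier transform is supported in $[-1/\delta,1/\delta]$. For each $j$, at most $C\delta^{-1/2}$ indices $l$ satisfy $|j^2-l^2|\leq1/\delta$. Therefore
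\[
\int_J\Big|\sum_jp_je^{ij^2t}\Big|^2dt\leq C\delta\sum_{|j^2-l^2|\leq1/\delta}|p_j||p_l|\leq C\delta^{1/2}\|p\|_{\ell^2}^2.
\]
By duality, $\|\F(\one_Jg)\|_{\ell^2}\leq C\delta^{3/4}\|g\|_\infty$. We apply this to the first two terms of \eqref{eq:ode}. The last two are bounded in $\ell^2$, so $\|b\|_{C^{3/4}([0,T],\ell^2)}\leq C$.

\step{Step 3: The terms $\rho^1$ and $\rho^3$.}
We have $e^{i\theta}\partial_x\psi(t,0)=\kappa\sum_ll^{-2}b_l(t)e^{-il^2t}$, and the same formula holds at $x=\pi$ with a factor $(-1)^l$. The $b_l$ are uniformly Lipschitz, so an integration by parts in time gives
\[
|\rho^1_j(t)|\leq C\sum_l\frac{1}{l^2(1+|j^2-l^2|)}.
\]
The right-hand side is summable in $j$, because $|j^2-l^2|\geq(j-l)^2$. Next, the Cauchy--Schwarz inequality gives $|\sigma_j^3|\leq Cj^{-3/2}+j^{-1}|\la r',e_j\ra|$. Hence the tails of $\rho^1(t)$ and $\rho^3(t)$ are at most $\eps_N$ in $\ell^1$.

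\step{Step 4: The term $\rho^2$.}
For $p\neq0$, set $y^p_j(t):=\int_0^t\widehat W(s,p)e^{i(2jp-p^2)s}ds$, so that
\[
\rho_j^2(t)=-i\sum_{p\neq0}\int_0^tb_{j-p}\,dy_j^p.
\]
For fixed $p$, the frequencies $2jp-p^2$ are distinct integers. By Bessel's inequality, $\|y^p\|_{C^{1/2}([0,T],\ell^2)}\leq Cp^{-2}$. The coordinatewise product is continuous from $\ell^2\times\ell^2$ to $\ell^1$, and $\frac23+\frac12>1$. Young's inequality for Stieltjes integrals \cite{Y36}, whose proof by Riemann sums applies to any continuous bilinear map, thus reads
\[
\Big\|\int_0^tf\,dy\Big\|_{\ell^1}\leq C\|f\|_{C^{2/3}([0,T],\ell^2)}\|y\|_{C^{1/2}([0,T],\ell^2)}.
\]
If $j>N$ and $|p|\leq N/2$, then $j-p>N/2$. The remaining values of $p$ contribute $O(1/(N+1))$. This proves \eqref{eq:tail1}. The same splitting in $p$, with Minkowski's inequality in place of Young's, proves \eqref{eq:tail2}.
\end{proof}

\subsection{Dependence on the control}

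\begin{lem}\label{lem:weak}
Let $\psi,\tilde\psi$ be the solutions with real controls $u,\tilde u$ and the same initial state $\psi_0\in H^3_{(0)}$. Let $w,\tilde w$ be their traces. Then
\[
\|\tilde\psi-\psi\|_{C^0([0,T],L^2)}\leq C\|\psi_0\|_{H^3_{(0)}}\|\tilde u-u\|_*,\qquad
\|\tilde w-w\|_\infty\leq C\|\psi_0\|_{H^3_{(0)}}\|\tilde u-u\|_*^{1/3}\|\tilde u-u\|_\infty^{2/3}.
\]
\end{lem}

\begin{proof}
Duhamel's formula gives
\[
\tilde\psi(t)-\psi(t)=iU_{\tilde u}(t)\int_0^t(\tilde u-u)(s)\,U_{\tilde u}(s)^{-1}\mu\psi(s)\,ds.
\]
Since $\mu\psi$ is bounded in $H^2\cap H^1_0$ and Lipschitz in $L^2$, the map $s\mapsto U_{\tilde u}(s)^{-1}\mu\psi(s)$ is Lipschitz in $L^2$. An integration by parts gives the first estimate. Interpolating with the Lipschitz dependence in $H^3_{(0)}$ bounds $\tilde\psi-\psi$ in $H^2\subset C^1$. Together with $|\tilde\theta-\theta|\leq C\|\tilde u-u\|_*$, this gives the second estimate.
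\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}(ii)]
By \eqref{eq:decomp} and (P1)--(P3), $U_u(T)$ is bounded on $X$, even for complex $u$, and it preserves $X_0$ when $u$ is regulated. For real $u$, the same holds for the inverse, thanks to the time reversal identity
\begin{equation}\label{eq:reverse}
U_u(T)^{-1}f=\overline{U_{u(T-\cdot)}(T)\overline f}.
\end{equation}
For $p$ as in (P4), the function $u\mapsto\sum_jp_jj^3\la U_u(T)\psi_0,e_j\ra$ is holomorphic on $L^\infty((0,T),\C)$. It is bounded on bounded sets, uniformly in $p$. Cauchy's inequalities bound its first two differentials, again uniformly in $p$. By (P4), the map $u\mapsto U_u(T)\psi_0\in X$ is thus $C^1$, with a differential which is Lipschitz on bounded sets. Formula \eqref{eq:diff} is Duhamel's formula in $L^2$. The case of $X_0$ follows because this subspace is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}(iii)]
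An upper index $n$ refers here to the control $u^n$. By Lemma \ref{lem:weak}, $w^n\to w$ uniformly and $b^n(T)\to b(T)$ coordinatewise. Also $\theta^n(T)\to\theta(T)$. From the definition of $\leadsto$, we get $\F(v^nw^n)\to\F(vw)$ in $Y$. Hence $\rho^n(T)\to\rho(T)$ coordinatewise, and it remains to show that the $\ell^1$ tails of $\rho^n(T)$ are uniformly small.

Fix $t$. Approximating $\one_{[0,t]}w^\pm$ in $L^2$ by continuous functions, we see that $\F(\one_{[0,t]}v^nw^n)$ converges in $\ell^2$. Its $\ell^2$ tails are therefore uniformly small. Let
\[
f_N(t):=\sup_n\|b^n(t)^{>N}\|_{\ell^2},\qquad f:=\lim_{N\to\infty}f_N.
\]
By \eqref{eq:decomp} and \eqref{eq:tail2}, $f(t)\leq C\int_0^tf$, so $f=0$. The $f_N$ are continuous and decrease to $0$, so they converge uniformly. Interpolation with the $C^{3/4}$ bound gives $\sup_n\|(b^n)^{>N}\|_{C^{2/3}([0,T],\ell^2)}\to0$, and \eqref{eq:tail1} concludes the proof.
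\end{proof}

\section{Solvability of moment problems along the squares}\label{sec:moment}

Let $R(q)$ be the number of squares modulo $q$, including $0$. If $q$ is a product of distinct odd primes, then $R(q)/q=\prod_{p\mid q}\frac{p+1}{2p}$. Consequently,
\begin{equation}\label{eq:sparse}
\inf_qR(q)/q=0.
\end{equation}
For $\tau=2\pi/q$, the numbers $e^{ij^2\tau}$, $j\geq0$, take only $R(q)$ values.

\subsection{Real bounded solutions on an arbitrary interval}

\begin{prop}\label{prop:moment}
Let $L>0$, and let $\beta\in\R$ satisfy $2\beta\notin\Z$. There are $C>0$ and $\eps_N\to0$ such that the following holds for every interval $J$ of length $L$, every $z\in\cY$ and every integer $N\geq0$. There is $v\in\cU$, supported in $J$, such that
\[
\int_Jv(t)e^{i(j^2+\beta)t}dt=z_j\quad\text{for all }j>N,\qquad\|v\|_\infty\leq C\|z\|_Y,\qquad\|v\|_*\leq\eps_N\|z\|_Y.
\]
\end{prop}

\begin{proof}
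By (P2), we may assume that $J=[0,L]$.

\step{Step 1: An oscillating lift.}
Take a periodic lift $g_0$ of $z$ with $\|g_0\|_\infty\leq4\|z\|_Y$, continuous if $\cY=Y_0$. Let $K_N$ be the Fej\'er kernel of degree $N^2$ and mass one, and put $g:=g_0-K_N*g_0$. Then $(\F(\one_{[0,2\pi]}g))_j=z_j$ for $j>N$, and $\|g\|_\infty\leq2\|g_0\|_\infty$. For all $s$ and $t$,
\[
\Big|\int_s^tg\Big|\leq2\|g_0\|_\infty\int_{-\pi}^\pi|y|K_N(y)\,dy,
\]
and the last integral tends to $0$. Set $h_0:=e^{-i\beta t}g$ on $[0,2\pi)$. After an integration by parts, the integrals of $h_0$ over subintervals satisfy a bound of the same kind.

\step{Step 2: Folding the lift into $J$.}
By \eqref{eq:sparse}, choose $q$ such that $2R\tau\leq L$, where $R=R(q)$ and $\tau=2\pi/q$. The set $Z:=\{e^{i(j^2+\beta)\tau};\ j\geq1\}$ has at most $R$ elements. It is disjoint from $\overline Z$, because $j^2+l^2+2\beta$ is never a multiple of $q$. By Lagrange interpolation, for $0\leq a<q$ there is a polynomial $P_a(\zeta)=\sum_{m<2R}c_{am}\zeta^m$ equal to $\zeta^a$ on $Z$ and to $0$ on $\overline Z$. Define $h$ on $[0,2R\tau)$ by
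\[
h(t+m\tau):=\sum_{a<q}c_{am}h_0(t+a\tau),\qquad0\leq t<\tau,\quad 0\leq m<2R.
\]
For every real $\omega$,
\[
\int h(t)e^{i\omega t}dt=\sum_{a<q}P_a(e^{i\omega\tau})\int_0^\tau h_0(t+a\tau)e^{i\omega t}dt.
\]
This equals $z_j$ when $\omega=j^2+\beta$ with $j>N$, and it vanishes when $\omega=-(j^2+\beta)$. Hence $v:=h+\overline h$ solves the moment problem. The estimates follow from Step 1, since the $c_{am}$ depend only on $\beta$ and $L$.
\end{proof}

\subsection{Two-valued approximations}

\begin{prop}\label{prop:chatter}
Let $u\in L^\infty((0,T),[u_-,u_+])$ and let $J\subset[0,T]$ be a finite union of intervals. There is a sequence $u^n\leadsto u$ such that $u^n=u$ outside $J$ and $u^n$ is two-valued on $J$. If $u$ is a step function on $J$, the $u^n$ can be taken to be step functions on $J$.
\end{prop}

\begin{proof}
\step{Step 1: Measurable controls.}
Let $I$ be a subinterval of $J$. Consider the functions $\tilde u:I\to[u_-,u_+]$ such that $\int_I(\tilde u-u)e^{ij^2t}dt=0$ for all $j\geq0$. They form a nonempty, convex, weak-$*$ compact set. Let $\tilde u$ be an extreme point. We claim that it is two-valued almost everywhere.

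If not, then for some $\eps>0$ the set $A:=\{u_-+\eps\leq\tilde u\leq u_+-\eps\}$ has positive measure. Choose $q$ such that $2R\tau<|A|$, with $R=R(q)$ and $\tau=2\pi/q$. Since
\[
\int_0^\tau\#\{a\in\Z;\ t+a\tau\in A\}\,dt=|A|,
\]
there are a set $A_0\subset[0,\tau)$ of positive measure and $2R+1$ integers $a$ such that $A_0+a\tau\subset A$. The conditions $\sum_ax_ae^{ij^2a\tau}=0$, $j\geq0$, amount to at most $2R$ real equations, so they have a nonzero real solution $(x_a)$. All the moments of $\sum_ax_a\one_{A_0+a\tau}$ then vanish. A small multiple of this function can be added to or subtracted from $\tilde u$, which contradicts extremality.

Now split $J$ into intervals of length at most $1/n$, and let $u^n$ be given by the claim on each of them. If $f^n$ is constant on each of these intervals, then $\int(u^n-u)f^n=0$ and $\F((u^n-u)f^n)=0$. Every continuous $f$ is a uniform limit on $J$ of such functions $f^n$, so $u^n\leadsto u$ by (P3).

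\step{Step 2: Step functions.}
It suffices to treat a constant $u=\alpha$ on an interval $J$. Let $h$ be a $2\pi$-periodic step function of mean zero with values in $\{u_--\alpha,u_+-\alpha\}$. Its Fourier coefficients are $O(1/|p|)$. Hence, for every subinterval $I$ of $J$ and every $\omega\geq1$,
\[
\|\F(\one_Ih(\omega\,\cdot))\|_{\ell^1}\leq C\sum_{p\geq1}\frac{S(p\omega)}{p},\qquad S(x):=\sum_{j\geq1}\frac1{1+|j^2-x|}.
\]
Separating $j\leq2\sqrt\Omega$ from $j>2\sqrt\Omega$, one finds that the mean of $S$ over $[\Omega,2\Omega]$ is at most $C\Omega^{-1/2}\log(2\Omega)$ for $\Omega\geq1$. The mean of $\sum_pS(p\omega)/p$ over $\omega\in[\Omega,2\Omega]$ thus tends to $0$ as $\Omega\to\infty$. So this sum tends to $0$ along some sequence $\omega_n\to\infty$. Put $u^n:=\alpha+h(\omega_n\,\cdot)$ on $J$. The two conditions defining $\leadsto$ hold when $f$ is a step function, and therefore when $f$ is continuous.
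\end{proof}

\begin{cor}\label{cor:chatter}
Let $u\in\cU$ take its values in $[u_-,u_+]$, let $J$ be as above, $\psi_0\in\cX$ and $\eps>0$. There is $\tilde u\in\cU$, equal to $u$ outside $J$ and two-valued on $J$, such that
\[
\|U_{\tilde u}(T)\psi_0-U_u(T)\psi_0\|_X\leq\eps\qquad\text{and}\qquad\|\tilde u-u\|_*\leq\eps.
\]
\end{cor}

\begin{proof}
Combine Proposition \ref{prop:chatter} with Theorem \ref{thm:wp}(iii). In the regulated case, first replace $u$ on $J$ by a uniformly close step function with values in $[u_-,u_+]$, using Theorem \ref{thm:wp}(ii).
\end{proof}

\section{Approximate controllability and linearized system}\label{sec:approx}

\subsection{Spectral preliminaries}
For a real $Q\in H^4$, let $\lambda_j^Q$ be the Dirichlet eigenvalues of $-\partial_x^2+Q$. Let $\varphi_j^Q$ be the real normalized eigenfunctions with $(\varphi_j^Q)'(0)>0$. We use the following classical facts, see \cite[Chapters 2 and 3]{PT87} and \cite[Section 1.5]{M86}. The eigenvalues are simple. Eigenvalues and eigenfunctions depend analytically on $Q$. As $j\to\infty$,
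\begin{equation}\label{eq:asymp}
\lambda_j^Q=j^2+\widehat Q(0)+O(j^{-2}),\quad(\varphi_j^Q)'(0)=\kappa j+O(1),\quad(\varphi_j^Q)'(\pi)=(-1)^j\kappa j+O(1).
\end{equation}
Finally, if $|(\varphi_j^Q)'(0)|=|(\varphi_j^Q)'(\pi)|$ for all $j$, then $Q$ is invariant under $x\mapsto\pi-x$.

Let $\cQ$ be the compact convex set of the potentials $tV-\sigma\mu$ with $t\in[0,1]$ and $|\sigma|\leq|u_-|+|u_+|$.

\begin{lem}\label{lem:weights}
Let $0\leq s<7/2$ and $Q\in\cQ$.
\begin{enumerate}
\item[(i)] The norm $\|\psi\|_{Q,s}:=\sum_jj^s|\la\psi,\varphi_j^Q\ra|$ is equivalent to that of $E^s$.
\item[(ii)] If $u:[0,T]\to[u_-,u_+]$ has bounded variation, the norm of $U_u(T)$ on $E^s$ is at most $Ce^{C\Var(u)}$, where $C$ does not depend on $T$.
\item[(iii)] Replacing $e_j$ by $\varphi_j^Q$ in the definitions of $X$ and $X_0$ gives the same spaces, with equivalent norms.
\end{enumerate}
\end{lem}

\begin{proof}
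Let $Q,Q'\in\cQ$ with $d:=\|Q-Q'\|_{H^2}$ small. We first prove that
\begin{equation}\label{eq:overlap}
\sum_jj^s\big|\la\varphi_l^Q,\varphi_j^{Q'}\ra-\delta_{jl}\big|\leq Cd\,l^{s-1}.
\end{equation}
Put $f_j:=\la(Q'-Q)\varphi_l^Q,\varphi_j^{Q'}\ra=(\lambda_j^{Q'}-\lambda_l^Q)\la\varphi_l^Q,\varphi_j^{Q'}\ra$. The function $(Q'-Q)\varphi_l^Q$ has norm $O(d)$ in $L^2$ and $O(dl^2)$ in $H^2\cap H^1_0$. Hence $\sum_j(1+j^4/l^4)|f_j|^2\leq Cd^2$. Moreover, $|\lambda_j^{Q'}-\lambda_l^Q|\geq|j^2-l^2|/C$ for $j\neq l$. This follows from the bound $|\lambda_j^Q-j^2|\leq\|Q\|_\infty$, the simplicity of the eigenvalues and the compactness of $\cQ$. By the Cauchy--Schwarz inequality, the terms $j\neq l$ of \eqref{eq:overlap} contribute at most
\[
Cd\Big(\sum_{j\neq l}\frac{j^{2s}}{(1+j^4/l^4)(j^2-l^2)^2}\Big)^{1/2}\leq Cd\Big(l^{2s-2}+l^4\sum_{j>2l}j^{2s-8}\Big)^{1/2}\leq Cd\,l^{s-1}.
\]
The case $s=0$ gives $1-\la\varphi_l^Q,\varphi_l^{Q'}\ra^2\leq Cd^2l^{-2}$. This scalar product is positive, by continuity along the segment $[Q,Q']$. So the term $j=l$ is bounded as well.

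From \eqref{eq:overlap} we get $\|\psi\|_{Q',s}\leq(1+Cd)\|\psi\|_{Q,s}$. Subdividing a segment yields
\[
\|\psi\|_{Q',s}\leq e^{C\|Q-Q'\|_{H^2}}\|\psi\|_{Q,s}\qquad\text{for all }Q,Q'\in\cQ.
\]
This proves (i). The evolution with a constant potential $Q$ preserves $\|\cdot\|_{Q,s}$, so (ii) follows for step functions. For a general $u$, use step approximations of no larger variation and Fatou's lemma.

Finally, apply \eqref{eq:overlap} with $s=3$ along a subdivision of $[0,Q]$. It shows that the sequences $(j^3\la\psi,\varphi_j^Q\ra)_j$ and $(j^3\la\psi,e_j\ra)_j$ differ in $\ell^1$ by at most $C\|\psi\|_{E^2}$. By (i) and the Cauchy--Schwarz inequality, $\|\psi\|_{E^2}$ is controlled by the $\ell^2$ norm of either sequence. Together with (P1), this gives (iii).
\end{proof}

From now on, and until the proof of the converse part of Theorem \ref{thm:main}, we assume \eqref{H1} and \eqref{H2}. In particular, $\mu$ is not constant.

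\begin{lem}\label{lem:choice}
There are $k\geq1$ and $c\in(u_-,u_+)$ such that, for $Q=V-c\mu$,
\[
\gamma_\mu^+(\varphi_k^Q)\neq0,\qquad\gamma_\mu^-(\varphi_k^Q)\neq0,\qquad2\big(\widehat Q(0)-\lambda_k^Q\big)\notin\Z.
\]
\end{lem}

\begin{proof}
The product $\gamma_\mu^+(\varphi_k^Q)\gamma_\mu^-(\varphi_k^Q)$ is analytic in $c\in\R$. Suppose that it vanishes identically for every $k$. This means that $|\mu'(0)(\varphi_k^Q)'(0)|=|\mu'(\pi)(\varphi_k^Q)'(\pi)|$ for all $k$ and $c$. Letting $k\to\infty$ and using \eqref{H1}, we get $|\mu'(0)|=|\mu'(\pi)|\neq0$. Then $V-c\mu$ is symmetric for every $c$, contrary to \eqref{H2}. So, for some $k$, the first two conditions fail only on a discrete set of $c$.

By the min-max principle, $\lambda_k^Q/c\to-\max\mu$ as $c\to+\infty$, whereas $\widehat Q(0)/c\to-\widehat\mu(0)>-\max\mu$. The analytic function $c\mapsto\widehat Q(0)-\lambda_k^Q$ is thus not constant, and the third condition fails only on a countable set.
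\end{proof}

We fix such a pair $(k,c)$, drop the upper index $Q$, and set
\begin{gather*}
H:=-\partial_x^2+Q,\qquad\beta:=\widehat Q(0)-\lambda_k,\qquad\gamma^\pm:=\gamma_\mu^\pm(\varphi_k),\\
B_{jl}:=\la\mu\varphi_l,\varphi_j\ra,\qquad\eta:=\min(c-u_-,u_+-c).
\end{gather*}
The function $g:=H(\mu\varphi_k)$ belongs to $H^2$ and equals $-2\mu'\varphi_k'$ at the endpoints. Green's formula gives
\[
\lambda_j^2B_{jk}=g(0)\varphi_j'(0)-g(\pi)\varphi_j'(\pi)+\la-g''+Qg,\varphi_j\ra.
\]
In view of \eqref{eq:asymp},
\begin{equation}\label{eq:B}
ij^3B_{jk}=\gamma^\pm+O(1/j),\qquad\omega_j:=\lambda_j-\lambda_k=j^2+\beta+r_j,\qquad r_j=O(j^{-2}).
\end{equation}
We choose $j_0\geq k$ such that $B_{jk}\neq0$ and $\omega_j>|\omega_1|$ for all $j>j_0$.

\subsection{Approximate controllability}
A control of bounded variation with values in $[u_-,u_+]$ is called \emph{admissible}. Such a control is regulated. We view $SU(N)$ as acting on $\Span(\varphi_1,\dots,\varphi_N)$, and as the identity on the orthogonal complement.

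\begin{prop}\label{prop:approx}
Let $0\leq s<7/2$. For every $N$, the group $SU(N)$ lies in the closure $\cG$ of the propagators of admissible controls, for the strong operator topology of $E^s$. In particular, any state of $\Sph\cap E^s$ can be steered arbitrarily close in $E^s$ to any other one by an admissible control.
\end{prop}

\begin{proof}
The set $\cG$ is stable under composition, since composition is separately continuous. There are times $t_n\to+\infty$ such that $e^{-it_n\lambda_j}\to1$ for every $j$. By dominated convergence in the norm $\|\cdot\|_{Q,s}$, it follows that $e^{-itH}\in\cG$ for all real $t$.

Let $P_{jl}:=\la\cdot,\varphi_l\ra\varphi_j$. Let $\fg$ be the set of the skew-Hermitian finite combinations $M$ of the $P_{jl}$ such that $e^{tM}\in\cG$ for all $t\in\R$. By the product formulas for matrix exponentials, $\fg$ is a real Lie algebra. It is stable under conjugation by $e^{itH}$. Given $M\in\fg$ and $\omega>0$, let $M^{(\omega)}$ be the part of $M$ made of the entries $(j,l)$ with $\lambda_j-\lambda_l=\omega$. Taking Fourier coefficients of $t\mapsto e^{itH}Me^{-itH}$, we find that
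\begin{equation}\label{eq:component}
zM^{(\omega)}-\overline z\,(M^{(\omega)})^*\in\fg\qquad\text{for all }z\in\C.
\end{equation}

\step{Step 1: Resonant controls.}
For $\omega>0$, let $B^{(\omega)}:=\sum_{\lambda_j-\lambda_l=\omega}B_{jl}P_{jl}$. This sum is finite because the spectral gaps tend to infinity. We claim that $iK\in\fg$, where $K:=zB^{(\omega)}+\overline z(B^{(\omega)})^*$ and $z\in\C$.

Use the control $u^n(t):=c+\frac2n\Re(ze^{-i\omega t})$ on $[0,n]$. It is admissible for large $n$, and $\Var(u^n)\leq2|z|\omega$. Let $f$ be a finite combination of the $\varphi_l$. The function $\Psi_n(\sigma):=e^{in\sigma H}U_{u^n}(n\sigma)f$, $\sigma\in[0,1]$, solves
\[
\Psi_n'=iA_n\Psi_n,\qquad A_n(\sigma):=2\Re(ze^{-i\omega n\sigma})\,e^{in\sigma H}\mu e^{-in\sigma H}.
\]
The $A_n$ are uniformly bounded on $L^2$. Expanding in the eigenbasis shows that $\int_0^\sigma(A_n-K)\varphi_l\to0$ in $L^2$, uniformly in $\sigma$, for every $l$. The smooth curve $\Psi(\sigma):=e^{i\sigma K}f$ stays in the span of finitely many $\varphi_l$, so $\int_0^\sigma(A_n-K)\Psi\to0$ uniformly as well. Gronwall's lemma gives $\Psi_n(1)\to e^{iK}f$ in $L^2$.

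By Lemma \ref{lem:weights}, the operators $e^{inH}U_{u^n}(n)$ are uniformly bounded on $E^s$, and on $E^{s'}$ for $s<s'<7/2$. The convergence therefore holds in $E^s$, and it extends to all $f\in E^s$ by density. These operators belong to $\cG$, so $e^{iK}\in\cG$. As $z$ is arbitrary, the claim follows.

\step{Step 2: All but finitely many levels are connected.}
Write $j\sim l$ if $j=l$ or if $zP_{jl}-\overline zP_{lj}\in\fg$ for all $z\in\C$. Taking commutators shows that this is an equivalence relation. We prove that $j\sim k$ for all large $j$.

By Step 1 and \eqref{eq:B}, it suffices to check that, for large $j$, no pair $(p,l)\neq(j,k)$ satisfies $\lambda_p-\lambda_l=\omega_j$. For such a pair, $p\neq j$ and $\lambda_p-\lambda_j=\lambda_l-\lambda_k$. Suppose that there are such pairs along a sequence $j\to\infty$. Then $|\lambda_p-\lambda_j|\to\infty$, so $l\to\infty$ and $p\to\infty$. By \eqref{eq:asymp}, the integers $p^2-j^2-l^2$ converge to $\beta$. This is impossible, since $\beta\notin\Z$.

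\step{Step 3: All levels are connected.}
Assume that the finite set $I:=\{l;\ l\not\sim k\}$ is nonempty. Suppose first that $\Span(\varphi_l;\ l\in I)$ is invariant under multiplication by $\mu$. It then contains some $f\neq0$ with $(\mu-\sigma)f=0$ for a constant $\sigma$. As $\mu$ is not constant, $f$ vanishes on an open interval. Applying a suitable polynomial of $H$, we find an eigenfunction that vanishes on this interval, which is absurd.

Hence there are $l\in I$ and $p\notin I$ with $B_{lp}\neq0$. Let $\omega:=|\lambda_l-\lambda_p|$ and $M:=i(B^{(\omega)}+(B^{(\omega)})^*)\in\fg$. Choose $r\notin I$ larger than all the indices that occur in $M$. Then $\fg$ contains
\[
[M,P_{pr}-P_{rp}]=\la\cdot,\varphi_r\ra M\varphi_p-\la\cdot,M\varphi_p\ra\varphi_r.
\]
The part of this matrix at the frequency $\lambda_r-\lambda_l$ is a nonzero multiple of $P_{rl}$. By \eqref{eq:component}, $l\sim r$, a contradiction.

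Thus $\fg$ contains $\mathfrak{su}(N)$ for every $N$. For the last assertion, take $N$ so large that both states have small tails in $\|\cdot\|_{Q,s}$. Then rotate the first $N$ components of one state onto a positive multiple of those of the other.
\end{proof}

\subsection{The linearized system around the \texorpdfstring{$k$}{k}-th eigenstate}

\begin{prop}\label{prop:linear}
Let $J$ be a bounded interval of positive length. For every $f\in\cX$ orthogonal to $\varphi_1,\dots,\varphi_{j_0}$, there is $h\in\cU$, supported in $J$, such that
\[
i\int_Jh(t)\,e^{itH}\mu e^{-itH}\varphi_k\,dt=f\qquad\text{and}\qquad\|h\|_\infty\leq C_J\|f\|_X.
\]
\end{prop}

\begin{proof}
Put $z_j:=\la f,\varphi_j\ra/(iB_{jk})$ for $j>j_0$, and $z_j:=0$ otherwise. By \eqref{eq:B}, (P1), (P2) and Lemma \ref{lem:weights}(iii), we have $z\in\cY$ and $\|z\|_Y\leq C\|f\|_X$. It suffices to solve $\int_Jh(t)e^{i\omega_jt}dt=z_j$ for all $j\geq1$.

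Let $h^1$ be given by Proposition \ref{prop:moment} with $N=0$. The errors $d_j:=\int_Jh^1e^{i\omega_jt}dt-z_j$ satisfy
\[
d_j=ir_j\,\F(te^{i\beta t}h^1)_j+O(r_j^2\|h^1\|_\infty).
\]
By \eqref{eq:B} and Bessel's inequality, $\sum_j(1+\omega_j^2)|d_j|^2\leq C\|h^1\|_\infty^2$.

We now use the following result, see \cite[Appendix B]{BL10} or \cite[Theorem 3.3]{Bou}. Let $0=\nu_0<\nu_1<\cdots$ have gaps tending to infinity, and let $(a_n)$ satisfy $a_0\in\R$ and $\sum(1+\nu_n^2)|a_n|^2<\infty$. Then some real function of $H^1_0(J)$ has the moments $a_n$ at the frequencies $\nu_n$, and the square of its norm is bounded by a constant times this sum.

We apply it to the frequencies $|\omega_j|$, conjugating $d_j$ when $\omega_j<0$. Repeated frequencies occur only for $j\leq j_0$. For these indices the $d_j$ are the moments of the real function $h^1$, so the conditions are compatible and $d_k$ is real. We obtain a real $h^2\in H^1_0(J)\subset C^0(\overline J)$ with moments $d_j$, and $h:=h^1-h^2$ is a solution.
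\end{proof}

\section{Nonlinear control with two-valued controls}\label{sec:nonlinear}

\subsection{Exact regularization of the state}
Proposition \ref{prop:approx} requires a state in $E^3$. We show that every state of $\cX$ can be brought exactly into this space.

\begin{prop}\label{prop:reg}
For every $\psi_0\in\Sph\cap\cX$, there are $T>0$ and $u\in\cU$, with values in $[u_-,u_+]$, such that $U_u(T)\psi_0\in E^3$.
\end{prop}

\begin{proof}
\step{Step 1: A model problem.}
Let $w_*:=(\gamma^+e^{i\beta t},\gamma^-e^{i\beta t})$ and $T=2\pi n$. Given $z\in\cY$ and $N\geq0$, apply Proposition \ref{prop:moment} to the sequence $(z_j/(n\gamma^\pm))_j$ on each of the $n$ periods, and add the results. We obtain $y\in\cU$ such that
\begin{equation}\label{eq:model}
\F(yw_*)^{>N}=z^{>N},\qquad\|y\|_\infty\leq\frac{C_0}{n}\|z\|_Y,\qquad\|y\|_*\leq\eps_N\|z\|_Y.
\end{equation}
Here $C_0$ is independent of $n$ and $N$, and $\eps_N\to0$. We also record that, by (P2) and (P3),
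\begin{equation}\label{eq:pair}
\|\F(yw)\|_Y\leq2n\|y\|_\infty\|w\|_\infty\qquad\text{for every pair $w$ on }[0,T].
\end{equation}

\step{Step 2: Preparation of the state.}
Let $w[v]$ denote the traces of the solution with control $c+v$. By \eqref{eq:asymp}, for all $t\geq0$,
\[
|w[0](t)-w_*(t)|\leq C\|\psi_0-\varphi_k\|_{E^1}.
\]
We have $\cX\subset E^1$, and admissible controls preserve $\cX$. By Proposition \ref{prop:approx} with $s=1$, we may thus assume that $\|w[0]-w_*\|_\infty\leq1/(16C_0)$ on $[0,+\infty)$. Let $z^0:=b(0)\in\cY$, and fix $n$ such that $2C_0\|z^0\|_Y\leq n\eta$. From here on, constants may depend on $n$ and $\psi_0$, but not on $N$.

\step{Step 3: Iteration.}
Put $v^0:=0$. Given $v^m$ and $z^m$, let $y^m$ solve \eqref{eq:model} for $z=-z^m$, and set
\[
v^{m+1}:=v^m+y^m,\qquad z^{m+1}:=\F\big(y^m(w[v^{m+1}]-w_*)\big)+\F\big(v^m(w[v^{m+1}]-w[v^m])\big).
\]
By induction on $m$,
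\begin{equation}\label{eq:invariant}
\big(b(0)+\F(v^mw[v^m])\big)^{>N}=(z^m)^{>N}.
\end{equation}
We claim that $\|z^m\|_Y\leq2^{-m}\|z^0\|_Y$ for all $m$, provided $N$ is large enough. Assume this up to rank $m$. Then $\|v^m\|_\infty$ and $\|v^{m+1}\|_\infty$ are at most $\eta$, and $\|v^{m+1}\|_*\leq2\eps_N\|z^0\|_Y$. Lemma \ref{lem:weak} gives, with $C$ independent of $m$,
\[
\|w[v^{m+1}]-w[0]\|_\infty\leq C\eps_N^{1/3},\qquad\|w[v^{m+1}]-w[v^m]\|_\infty\leq C\eps_N^{1/3}\|z^m\|_Y.
\]
By \eqref{eq:model} and \eqref{eq:pair},
\[
\|z^{m+1}\|_Y\leq\Big(2C_0\Big(\frac1{16C_0}+C\eps_N^{1/3}\Big)+2n\eta\,C\eps_N^{1/3}\Big)\|z^m\|_Y\leq\frac12\|z^m\|_Y
\]
for large $N$, which proves the claim.

Hence $v^m$ converges in $\cU$ to some $v$ with $\|v\|_\infty\leq\eta$. By \eqref{eq:invariant}, the sequence $b(0)+\F(vw[v])$ has finite support. By \eqref{eq:decomp}, the control $u=c+v$ gives $b(T)\in\ell^1$.
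\end{proof}

\subsection{Reaching an open set with two-valued controls}

\begin{prop}\label{prop:local}
There are $T>0$, $\psi_*\in\Sph\cap E^3$ and $\eps>0$ with the following property. Every $\psi_f\in\Sph\cap\cX$ with $\|\psi_f-\psi_*\|_X\leq\eps$ equals $U_u(T)\varphi_k$ for some two-valued control $u$. If $\cX=X_0$, then $u$ can be chosen to be a switching control.
\end{prop}

\begin{proof}
Let $\cD:=\{p\in\Span_\C(\varphi_1,\dots,\varphi_{j_0});\ \Re\la p,\varphi_k\ra=0\}$. This is a real space of dimension $d:=2j_0-1$. For a control $u$ and a time $t$, define a real linear form on $\cD$ by
\[
\ell_{u,t}(p):=\Re\la i\mu U_u(t)\varphi_k,U_u(t)p\ra.
\]

\step{Step 1: A reference control.}
We claim that, for every $p\in\cD\setminus\{0\}$, any admissible control can be extended to an admissible control $u$ on some $[0,t]$ such that $\ell_{u,t}(p)\neq0$. Write $p=i\alpha\varphi_k+p'$ with $\alpha\in\R$ and $p'\perp\varphi_k$. By Proposition \ref{prop:approx}, suitable extensions bring $(U_u(t)\varphi_k,U_u(t)p')$ arbitrarily close in $L^2\times L^2$ to any orthogonal pair $(f,g)$ with $\|f\|_{L^2}=1$ and $\|g\|_{L^2}=\|p'\|_{L^2}$. If the claim fails, then
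\[
\alpha\la\mu f,f\ra+\Re\la i\mu f,g\ra=0
\]
for all such pairs. Changing the phase of $g$, we get $\alpha\la\mu f,f\ra=0$ and $\la\mu f,g\ra=0$. Since $\mu$ is not constant, $\alpha=0$ and $p'=0$, a contradiction.

Applying the claim $d$ times, we build an admissible control $u_*$ on some $[0,T]$ and times $0=\tau_0<\tau_1<\dots<\tau_d$ such that the forms $\ell_{u_*,\tau_m}$, $1\leq m\leq d$, are linearly independent. We arrange that $u_*=c$ on the disjoint intervals $[\tau_m,\tau_m+1]\subset[0,T]$, $0\leq m\leq d$. By Lemma \ref{lem:weights}(ii), $\psi_*:=U_{u_*}(T)\varphi_k$ belongs to $E^3$.

By Lemma \ref{lem:weak} and continuity in time, there are $\eps_*>0$ and $\delta\in(0,1)$ with the following property. Suppose that $u$ takes its values in $[u_-,u_+]$, that $\|u-u_*\|_*\leq\eps_*$, and that $J_m\subset[\tau_m,\tau_m+\delta]$ are intervals of positive length. Then the $d$ forms
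\begin{equation}\label{eq:forms}
\frac1{|J_m|}\int_{J_m}\ell_{u,t}\,dt,\qquad1\leq m\leq d,
\end{equation}
are a basis of the dual of $\cD$, and the dual basis is bounded independently of $u$ and of the $J_m$.

For $n\geq0$, put
\[
D_n:=\bigcup_{m=0}^d[\tau_m,\tau_m+2^{-n}\delta],\qquad W_n:=D_n\setminus D_{n+1}.
\]
Let $\mathcal C_n$ be the set of the controls $u\in\cU$ with values in $[u_-,u_+]$ such that $u=c$ on $D_n$ and $\|u-u_*\|_*\leq\eps_*$.

\step{Step 2: Exact corrections supported in $W_n$.}
We prove that for all $n\geq0$ and $\alpha>0$, there is $\eps(n,\alpha)>0$ such that the following holds. If $u\in\mathcal C_n$, $\psi_f\in\Sph\cap\cX$ and $\|U_u(T)\varphi_k-\psi_f\|_X\leq\eps(n,\alpha)$, then
\[
U_{u+h}(T)\varphi_k=\psi_f\quad\text{for some $h\in\cU$ supported in $W_n$ with }\|h\|_\infty\leq\alpha.
\]
Let $\Pi f:=f-\Re\la f,\varphi_k\ra\varphi_k$. For $h\in\cU$ supported in $W_n$, define
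\[
\Theta(h):=\Pi\,U_u(T)^{-1}U_{u+h}(T)\varphi_k\in\Pi\cX.
\]
Then $\Theta(0)=0$. By Theorem \ref{thm:wp}(ii), $d\Theta$ is Lipschitz on the unit ball, and $d\Theta(0)$ is bounded, both uniformly in $u\in\mathcal C_n$. Moreover,
\[
d\Theta(0)h=i\int_0^Th(t)\,U_u(t)^{-1}\mu\,U_u(t)\varphi_k\,dt.
\]
Let $J_0,\dots,J_d$ be the components of $W_n$, and let $f\in\Pi\cX$. By \eqref{eq:forms}, there is $h^1=\sum_{m=1}^dx_m\one_{J_m}/|J_m|$, with $x\in\R^d$ and $|x|\leq C\|f\|_X$, such that $f-d\Theta(0)h^1$ is orthogonal to $\varphi_1,\dots,\varphi_{j_0}$. For $t\in J_0$ we have $U_u(t)=e^{-itH}$, since $u=c$ on $[0,2^{-n}\delta]$. Proposition \ref{prop:linear} thus provides a preimage of this difference supported in $J_0$. Altogether, $f$ has a preimage of norm at most $K_n\|f\|_X$, where $K_n$ does not depend on $u\in\mathcal C_n$.

By the theorem of Graves \cite{G50}, every $f$ in a ball of $\Pi\cX$ equals $\Theta(h)$ for some $h$ with $\|h\|_\infty\leq2K_n\|f\|_X$. The radius of this ball depends only on $K_n$ and on the Lipschitz constant of $d\Theta$. We apply this to $f=\Pi\,U_u(T)^{-1}\psi_f$, whose norm is at most $C\eps(n,\alpha)$. The unit vectors $U_u(T)^{-1}\psi_f$ and $U_u(T)^{-1}U_{u+h}(T)\varphi_k$ are close to $\varphi_k$ and have the same image under $\Pi$. They are therefore equal.

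\step{Step 3: Shrinking the windows.}
Put
\[
\alpha_n:=\min\big(\eta,\,2^{-n-3}\eps_*/T\big),\qquad\eps_n:=\min\big(\eps(n,\alpha_n),\,2^{-n}\big),\qquad\eps:=\eps_0/2.
\]
Let $\psi_f\in\Sph\cap\cX$ satisfy $\|\psi_f-\psi_*\|_X\leq\eps$. We construct controls $u^n\in\mathcal C_n$, two-valued outside $D_n$, such that
\[
\|U_{u^n}(T)\varphi_k-\psi_f\|_X\leq\eps_n,\qquad\|u^n-u_*\|_*\leq(1-2^{-n-1})\eps_*.
\]
The control $u^0$ is given by Corollary \ref{cor:chatter}, applied to $u_*$ on the complement of $D_0$. Suppose that $u^n$ is known. Step 2 gives $h^n$, supported in $W_n$, such that $u^n+h^n$ reaches $\psi_f$ exactly. This control takes its values in $[u_-,u_+]$, and $\|h^n\|_*\leq2^{-n-3}\eps_*$. We apply Corollary \ref{cor:chatter} to it on $W_n$, with precision $\min(\eps_{n+1},2^{-n-3}\eps_*)$. The resulting control $u^{n+1}$ has the required properties.

Since $u^{n+1}=u^n$ outside $W_n$, the sequence $(u^n)$ converges in $L^2(0,T)$ to a two-valued control $u$, and $U_u(T)\varphi_k=\psi_f$. In the regulated case, $u$ is a step function outside each $D_n$. Its discontinuities can then accumulate only at $\tau_0,\dots,\tau_d$.
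\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\step{Step 1: Controllability.}
Let $\psi_f\in\Sph\cap\cX$, and let $\psi_*$ and $\eps$ be as in Proposition \ref{prop:local}. By Proposition \ref{prop:reg}, followed by Proposition \ref{prop:approx} with $s=3$, a control of $\cU$ with values in $[u_-,u_+]$ steers $\overline{\psi_f}$ within $\eps/2$ of $\overline{\psi_*}$ in $X$. By Corollary \ref{cor:chatter}, a two-valued control of $\cU$ steers $\overline{\psi_f}$ to a state $\overline{\psi_1}\in\Sph\cap\cX$ with $\|\psi_1-\psi_*\|_X\leq\eps$. By \eqref{eq:reverse}, the reversed control steers $\psi_1$ to $\psi_f$. Proposition \ref{prop:local} steers $\varphi_k$ to $\psi_1$. So $\psi_f$ is reached from $\varphi_k$ by a two-valued control, which is a switching control if $\cX=X_0$.

Given $\psi_0\in\Sph\cap\cX$, apply this to the target $\overline{\psi_0}$ and reverse time. Since $\varphi_k$ is real, the resulting control steers $\psi_0$ to $\varphi_k$. Concatenating the two controls proves exact controllability in $\cX$.

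For $\cX=X_0$, this is (i); the inclusion $H^s_{(0)}\subset X_0$ is Proposition \ref{prop:sobolev} below. For $\cX=X$, it gives (ii), because bounded real controls preserve $\Sph\cap X$ by Theorem \ref{thm:wp}(ii).

\step{Step 2: Necessity of the assumptions.}
If \eqref{H2} fails, the dynamics commutes with the reflection $x\mapsto\pi-x$, and $e_1$ cannot be steered to $e_2$. If \eqref{H1} fails, then $w=0$, and \eqref{eq:decomp} shows that bounded controls preserve $E^3$. The function $\sum_je_j/(j^4\log(j+1))$ belongs to $H^{7/2}_{(0)}$ but not to $E^3$. After normalization, it cannot be reached from $e_1$. \qed

\section{The reachable space and Rudin's problem}\label{sec:rudin}

\subsection{Comparison with Sobolev spaces}
Let $K(N)$ be the best constant in the inequality $\|f\|_{L^4}\leq K(N)\|f\|_{L^2}$ for $f=\sum_{j\leq N}p_je^{ij^2t}$, with the normalized measure on $(0,2\pi)$. Expanding $f^2$ and using the divisor bound for sums of two squares gives the classical estimate $K(N)\leq C_\eps N^\eps$ for every $\eps>0$, see \cite{B89}.

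\begin{prop}\label{prop:sobolev}
If $z$ is supported in $\{1,\dots,N\}$, then $\|z\|_Y\leq CK(2N)^2\|z\|_{\ell^2}$. Consequently, $H^s_{(0)}\subset X_0$ for every $s>3$.
\end{prop}

\begin{proof}
Let $f=\sum p_je^{ij^2t}$ be as in (P4). A de la Vall\'ee Poussin mean $\tilde f$ of $f$ has the same coefficients for $j\leq N$, has none for $j>2N$, and satisfies $\|\tilde f\|_{L^1}\leq3\|f\|_{L^1}$. H\"older's inequality $\|\tilde f\|_{L^2}\leq\|\tilde f\|_{L^1}^{1/3}\|\tilde f\|_{L^4}^{2/3}$ gives $\|\tilde f\|_{L^2}\leq K(2N)^2\|\tilde f\|_{L^1}$. Hence $|\sum p_jz_j|\leq CK(2N)^2\|z\|_{\ell^2}$, which is the first assertion. The second follows by summing over dyadic blocks.
\end{proof}

\begin{rem}
The recent preprint \cite{D26} proves that $K(N)\leq C(\log N)^{1/4}$. Summing instead over the blocks $2^{2^n}\leq j<2^{2^{n+1}}$, one deduces that $X_0$ contains every $\psi$ such that, for some $\eps>0$,
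\[
\sum_jj^6\log^{1+\eps}(j+1)\,|\la\psi,e_j\ra|^2<\infty.
\]
So switching controls lose at most a logarithmic factor with respect to $H^3_{(0)}$. This refinement is not used elsewhere in the article.
\end{rem}

\subsection{Proof of Theorem \ref{thm:rudin}}
Assume (c). By (P4) and the Cauchy--Schwarz inequality, $\|z\|_Y\leq C\|z\|_{\ell^2}$. Hence $Y_0=Y=\ell^2$ and $X_0=H^3_{(0)}$, so (b) follows from Theorem \ref{thm:main}(i). Clearly (b) implies (a).

Assume (a). Every state of $\Sph\cap H^3_{(0)}$ is then reached from $e_1$ by a bounded control, so it belongs to $X$ by Theorem \ref{thm:wp}(ii). Thus $Y=\ell^2$, and the open mapping theorem gives $\|z\|_Y\leq C\|z\|_{\ell^2}$. For a finitely supported $p$, apply (P4) to $z=\overline p$:
\[
\|p\|_{\ell^2}^2\leq\|\overline p\|_Y\Big\|\sum_jp_je^{ij^2t}\Big\|_{L^1(0,2\pi)}\leq C\|p\|_{\ell^2}\Big\|\sum_jp_je^{ij^2t}\Big\|_{L^1(0,2\pi)}.
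\]
This is \eqref{eq:Lambda2}. \qed

\end{document}
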